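\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\def\M{{\mathfrak M}} \def\B{{\mathfrak B}} \def\U{{\mathfrak U}}
\def\Lo{{\mathfrak L}} \def\T{{\mathfrak T}} \def\HH{{\mathcal H}}
\def\D{{\mathcal D}} \def\OO{{\mathcal O}} \def\PP{{\mathbb P}}
\def\Z{{\mathbb Z}} \def\End{\mathrm{End}} \def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}} \def\ch{\mathrm{ch}}
\newcommand{\sect}[1]{\par\vspace{5mm}\noindent{\bf #1}\par\nopagebreak\vspace{2mm}}
\newcommand{\subsect}[1]{\par\vspace{3mm}\noindent{\em #1}\par\nopagebreak\vspace{1mm}}
\newcommand{\stm}[2]{\par\vspace{3mm}\noindent{\sc #1} {\it #2}\par\vspace{3mm}}
\def\pf{\noindent{\it Proof. }}
\def\qed{\hfill$\square$\par\vspace{3mm}}

\centerline{\Large\em The optimal Atiyah--Jones range for rational surfaces}

\vspace{5mm}

\begin{quote}{\small We determine, up to an additive constant, the range in which the moduli space of instantons of charge $k$ on a rational surface has the homotopy type of the space of all connections. The K\"ahler class is taken negative on the canonical class. For $SU(2)$ the range is $k$ if the surface is spin and $2k$ otherwise; in particular it is $2k$ on every blow-up. In higher rank it is always $2k$.}\end{quote}

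Let $P$ be a Hermitian bundle of rank $r\geq2$ over a compact K\"ahler surface $(X,\omega)$, with determinant $\Lambda$ and $c_2(P)=k$. Among the unitary connections inducing a fixed connection on $\Lambda$, those with anti-self-dual trace-free curvature minimise the Yang--Mills energy. These are the instantons of charge $k$. For trivial $\Lambda$ they are the usual $SU(r)$ instantons.

Divide by the gauge transformations of determinant one that are the identity at a base point. This gives the space ${\mathcal C}_k(X)$ of framed connections, which contains the moduli space ${\mathcal{MI}}_k(X)$ of framed irreducible instantons. The conjecture of Atiyah and Jones [AJ], first made for $S^4$, predicts that the connectivity of the inclusion
$$\iota_k\colon{\mathcal{MI}}_k(X)\longrightarrow{\mathcal C}_k(X)$$
tends to infinity with $k$.

Taubes [Ta] obtained a homotopy equivalence in the limit $k\to\infty$. Boyer, Hurtubise, Mann and Milgram [BHMM] proved the conjecture for $SU(2)$ on $S^4$, in a range of about $k/2$, and Kirwan [Ki] and Tian [Ti] treated larger groups on $S^4$. Hurtubise and Milgram [HM] proved it for ruled surfaces. Gasparim [Ga] passed from a surface to its blow-up, and obtained for $SU(2)$ on rational surfaces a homology isomorphism in degrees at most $\lfloor k/2\rfloor-c$. The analogous stabilisation of Betti numbers for moduli of torsion-free sheaves is studied in [CW].

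Here we find the best possible range on rational surfaces. Let $K$ be the canonical class, and put
$$s(X,\Lambda)=\begin{cases}1&\text{if $r=2$ and $\Lambda\equiv K \pmod 2$,}\\ 2&\text{otherwise.}\end{cases}\eqno(1)$$
Theorem 7.3 says that {\it if $X$ is rational and $K\cdot\omega<0$, then there is a constant $c$ such that, for all $k\geq 0$, the map $\iota_k$ is $(sk-c)$-connected and is not $(sk+c)$-connected.} For $SU(2)$ on a blown-up surface this is four times the range of [Ga], and it holds in homotopy. The condition $K\cdot\omega<0$ makes the moduli space smooth. It is automatic when $-K$ is effective, and it persists under blow-ups with small exceptional curves. Without it, the lower bound $sk-c$ still holds for the unobstructed instantons (Corollary 7.5). The two slopes recall a result of Bryan and Sanders [BS] in infinite rank: symplectic instantons give $BO(k)$ on $S^4$ but $BU(k)$ on $\overline{\mathbb{CP}}{}^2$.

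The proof starts from a case with no error term. After showing that the choice of stability only matters in real codimension $2k-c$ (section 1), we consider bundles on $\PP^1\times\PP^1$ whose degree on a fibre is not divisible by $r$. We prove that the holomorphic structures which are rigid on the general fibre form a weakly contractible space, for {\em every} $k$ (section 2). This is a scanning argument in the tradition of [Se2], [Gr] and [HM]. The new point is that jumps occur in complex codimension two, so that no stabilisation is needed. We then estimate the local charge near an exceptional divisor (section 3). The estimate allows us to use the stratification idea of [Ga] for blowing down as well as for blowing up (section 4). Birational moves then reach all cases with $s=2$ (section 5). For $s=1$ we must also treat the fundamental group and its sign representation (section 6). The upper bounds come from index bundles (section 7).

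\sect{1. Moduli of bundles and polarisations}

All surfaces are smooth, projective and rational. The letter $c$ denotes a constant that is independent of $k$ and may change from line to line. A map is $n$-connected if it is bijective on $\pi_i$ for $i<n$ and onto for $i=n$. For $n<0$ this is no condition.

Bundles come with an identification of their determinant with $\Lambda$, and they form an algebraic stack. Let $\B_k$ be the classifying space of the complex gauge group of determinant one. The homotopy type of an open substack $\U$ is the Borel construction on the corresponding space of integrable $\bar\partial$-operators. That space is therefore the homotopy fibre of $\U\to\B_k$. A superscript $f$ indicates a frame at a point. Adding frames does not change homotopy fibres. We often use that in a smooth stack the complement of a closed substack of complex codimension $\kappa$ has $(2\kappa-1)$-connected inclusion.

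A {\em polarisation} is a K\"ahler class, or the pull-back of one under the blow-up of a point. It is {\em admissible} if $K\cdot\omega<0$. Every rational surface has an admissible K\"ahler class. Let $\M_k=\M_k(X,\omega)$ be the stack of slope stable bundles. For admissible $\omega$ it is smooth, as $\Hom(E,E\otimes K)=0$. For a K\"ahler class, the Kobayashi--Hitchin correspondence [LT] identifies $\iota_k$ up to homotopy with $\M_k^f\to\B_k^f$. So we must find the connectivity of $\M_k\to\B_k$.

For a torsion-free sheaf $F$ of rank $\rho$ put
$$\nu(F)=\frac{c_1(F)}{\rho},\qquad \Delta(F)=c_2(F)-\frac{\rho-1}{2\rho}\,c_1(F)^2 .$$
Consider filtrations $0=E_0\subset\dots\subset E_l=E$, with $l\geq2$, whose quotients $F_i$ are torsion-free of ranks $r_i>0$. Put $\xi_{ij}=\nu(F_i)-\nu(F_j)$ and
$$\Theta=-\sum_{i<j}r_ir_j\Big(\frac{r-1}{2r}\,\xi_{ij}^2+\frac12\,K\cdot\xi_{ij}\Big).$$

\stm{Lemma 1.1}{Fix the ranks and Chern classes of the $F_i$, with $\Delta(F_i)\geq0$. The bundles having such a filtration with $\Hom(F_i,F_j\otimes K)=0$ for $i\leq j$ have codimension at least $\Delta(E)+\Theta-r^2$, measured from the expected dimension.}

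\pf As in [DL], deformations of the filtered bundle are governed by a complex with graded pieces $R\Hom(F_j,F_i)$, $i\leq j$. By Serre duality these have no $\Ext^2$. So the dimension of the stack of filtered bundles falls short of the expected dimension of the stack of bundles by $-\sum_{i<j}\chi(F_i,F_j)$. Forgetting the filtration does not raise the dimension. By Riemann--Roch,
$$-\sum_{i<j}\chi(F_i,F_j)=\sum_i(r-r_i)\Delta(F_i)-\sum_{i<j}r_ir_j\Big(1+\frac12\xi_{ij}^2+\frac12K\cdot\xi_{ij}\Big).$$
Now use $r-r_i\geq1$ and $\sum\Delta(F_i)=\Delta(E)+\frac1{2r}\sum_{i<j}r_ir_j\xi_{ij}^2$. \qed

\stm{Proposition 1.2}{For two admissible polarisations $\omega_0,\omega_1$, the stacks $\M_k(X,\omega_0)$ and $\M_k(X,\omega_1)$ agree outside codimension $k-c$.}

\pf Let $E$ be stable for $\omega_0$ but not for $\omega_1$, and put $\omega_t=(1-t)\omega_0+t\omega_1$. At the first $t$ where stability fails, $E$ is an extension of two $\omega_t$-semistable torsion-free sheaves $F_1,F_2$ of equal slope. Bogomolov's inequality gives $\Delta(F_i)\geq0$, and $\Hom(F_i,F_j\otimes K)=0$ because $K\cdot\omega_t<0$. Since $\xi_{12}\cdot\omega_t=0$, the Hodge index theorem bounds $\Theta$ below, uniformly in $t$. Apply Lemma 1.1. \qed

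\noindent{\sc Definition 1.3} Let $s\in\{1,2\}$. The pair $(X,\Lambda)$ {\em has slope $s$} if there is a $c$ such that $\M_k\to\B_k$ is $(sk-c)$-connected for all $k$.

\vspace{3mm}

By Proposition 1.2 this does not depend on the admissible polarisation. It is also unchanged by tensoring all bundles with a line bundle.

Write $\PP^1\times\PP^1=B\times C$, and call the curves $\{b\}\times C$ fibres. A bundle $\bigoplus\OO(d_j)$ on $\PP^1$, with $d_1\geq\dots\geq d_r$, has {\em spread} $d_1-d_r$. It is {\em balanced} if the spread is at most one. Let $\U_k$ be the stack of bundles on $B\times C$ that are balanced on the general fibre. Restriction to that fibre shows $\Hom(E,E\otimes K)=0$, so $\U_k$ is smooth.

\stm{Proposition 1.4}{On $B\times C$, with $\omega=-K/2$, the stacks $\U_k$ and $\M_k$ agree outside codimension $k-c$.}

\pf For a filtration as above, let $a_i$ and $h_i$ be the degrees of $\nu(F_i)-\nu(E)$ on a fibre and on $\omega$. Then $\sum r_ia_i=\sum r_ih_i=0$, and
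$$\Theta=(r-1)\sum r_ia_i^2+\Theta',\qquad
\Theta'=\sum_{i<j}r_ir_j(h_i-h_j)-(r-1)\sum r_ia_ih_i .$$
Put $R_j=\sum_{i\leq j}r_i$, $\alpha_j=\sum_{i\leq j}r_ia_i$ and $\beta_j=\sum_{i\leq j}r_ih_i$. Summation by parts gives
$$\Theta'=\sum_{j<l}\big(R_j(r-R_j)-(r-1)\alpha_j\big)(h_j-h_{j+1}),\eqno(2)$$
$$\Theta'=\sum_{j<l}\beta_j\big(r_j+r_{j+1}-(r-1)(a_j-a_{j+1})\big).\eqno(3)$$
It suffices to give each bundle lying in only one of the two stacks a filtration as in Lemma 1.1 with $\Theta'\geq0$.

If $E\in\U_k$ is not stable, take a filtration with semistable quotients and $h_1\geq\dots\geq h_l$. It satisfies the hypotheses of Lemma 1.1. A subsheaf of rank $R$ of $\OO(1)^d\oplus\OO^{r-d}$ has degree at most $\min(R,d)$. Hence $\alpha_j\leq R_j(r-R_j)/r$, and (2) is non-negative.

If $E$ is stable and not in $\U_k$, extend the Harder--Narasimhan filtration of the generic fibre by saturation. After a twist each $F_i$ is trivial on the general fibre, and $\Delta(F_i)$ is the length of $R^1p_*F_i(-1)$, where $p$ is the projection to $B$. So $\Delta(F_i)\geq0$. The required $\Hom$ groups vanish on the general fibre. Stability gives $\beta_j<0$. The numbers $a_j-a_{j+1}$ are positive integers. If $l=2$ then $a_1-a_2\geq2$, and if $l\geq3$ then $r_j+r_{j+1}\leq r-1$. In both cases (3) is non-negative. \qed

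\sect{2. Generically balanced bundles on $\PP^1\times\PP^1$}

The lemmas of this section lead to the following result.

\stm{Theorem 2.1}{If $r$ does not divide the degree of $\Lambda$ on a fibre, then $\U_k\to\B_k$ is a weak homotopy equivalence for every $k\in\Z$.}

We identify $\bar\partial$-operators of fixed determinant with operators on the projective bundle of $P$. A point $b\in B$ is a {\em jump} if the bundle $E_b$ on the fibre over $b$ is not balanced.

The operators on a single fibre form an affine space. Those of a given splitting type form a submanifold of complex codimension $\sum_{i,j}\max(0,d_i-d_j-1)$, see [AB]. This number equals $1$ only for twists of $\OO(1)\oplus\OO^{r-2}\oplus\OO(-1)$, whose degree is divisible by $r$. So under our hypothesis {\em the unbalanced operators have real codimension at least four.}

\subsect{2.1 Holomorphic and smooth families}

Let $R\subset B$ be a compact connected region, possibly with corners, or a curve. Let $A\subset R$ be a finite union of curves and closed regions. We use two spaces of germs along $R$, both required to have no jumps on $A$.

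\begin{itemize}
\item $\HH(R,A)$ consists of the pairs $(J,\bar\partial)$. Here $J$ is {\em any} positively oriented complex structure on $B$ near $R$, and $\bar\partial$ is an integrable operator near $R\times C$ for the product structure, with finitely many jumps in $R$.
\item $\D(R,A)$ consists of the smooth families of operators on the fibres.
\end{itemize}
As usual, a space of germs is understood through its smooth compact families, each defined on a common neighborhood of $R$. Such a family has no jumps on some neighborhood of $A$. Call $(R,A)$ {\em good} if the forgetful map $\HH(R,A)\to\D(R,A)$ is a weak equivalence.

The space $\D(B,\emptyset)$ is affine. By uniformisation, $\HH(B,\emptyset)$ is a fibre bundle over the contractible space of complex structures on the sphere. Its fibre is the homotopy fibre of $\U_k\to\B_k$. So Theorem 2.1 says that $(B,\emptyset)$ is good. We record four properties.

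\vspace{2mm}\noindent
(P1) {\it The pair $(R,R)$ is good.} Given $J$ and the operators on the fibres, integrability is an inhomogeneous linear equation for the $B$-component of $\bar\partial$. Away from jumps its obstruction space $H^1(C,\End_0E_b)$ vanishes, and the Green operator gives a preferred solution. An element of $\HH$ is there just a smooth section of a fibre bundle over $B$. Its value at $b$ consists of a complex structure on $T_bB$, a balanced operator, and a vector in $H^0(C,\End_0E_b)\otimes \Lambda^{0,1}_b$. The first and third choices are contractible.

\vspace{2mm}\noindent
(P2) {\it Both spaces are invariant under isotopy.} Since $J$ is allowed to vary, both are natural for orientation preserving embeddings. Thus we may shrink $(R,A)$ by an isotopy, or thicken $A$ by a collar, without changing their homotopy types.

\vspace{2mm}\noindent
(P3) {\it Cutting $R$ along curves $W\subset A$ expresses both spaces as homotopy fibre products of the spaces for the pieces.} They are strict fibre products because germs glue. Restriction to $W$ is a fibration, since homotopies can be lifted within a neighborhood of $W$ without jumps, where we are dealing with sections of a fibre bundle.

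\vspace{2mm}\noindent
(P4) {\it Let $W_t$, $0<t<1$, be disjoint parallel curves, called walls. Then $\HH(R,A)$ is weakly equivalent to the realisation of the semi-simplicial space}
$$\coprod_{t_0<\dots<t_p}\HH(R,A\cup W_{t_0}\cup\dots\cup W_{t_p}),$$
{\it and likewise for $\D$.} This is the nerve of the family of open sets $\HH(R,A\cup W_t)$. They cover, because there are only finitely many jumps. For $\D$, having a jump on each of $N$ given walls is a condition of real codimension at least $3N$. So the complement of the union has infinite codimension.

\subsect{2.2 Bundles over a square}

Let $I=[0,1]$ and let $R=I^2$ be a square in $B$.

\stm{Lemma 2.2}{{\rm(a)} Every path component of $\HH(R,A)$ contains an element without jumps. {\rm(b)} The pair $(R,\emptyset)$ is good.}

\pf We first construct perturbations. Let $E$ be a holomorphic structure over $D\times C$, where $D$ is an open disc. Choose an annulus $C_0\subset C$, and a function $\chi$ on $C_0$ equal to $0$ near one end and to $1$ near the other. Given a holomorphic section $\psi$ of $\End_0E$ over $D\times C_0$, conjugate $\bar\partial$ there by $\exp(\chi\psi)$. The result is integrable, and it is unchanged near both ends of $C_0$. So it is a new structure on $D\times C$. To first order, $E_b$ changes by the \v Cech class of $\psi(b,\cdot)$ in $H^1(C,\End_0E_b)$.

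As $D\times C_0$ is Stein, these classes can be prescribed at any finite set of points $b$. In a compact family, after slightly shrinking $D\times C_0$, the bundles on it can be trivialised locally in the parameter. A partition of unity in the parameter then gives finite-dimensional spaces of perturbations to which Sard's theorem applies.

(a) By compactness, finitely many $\psi$ span $H^1(C,\End_0E_b)$ for every $b\in R$. Since $4>\dim R$, a general small perturbation has no jumps. Small perturbations stay in $\HH(R,A)$.

(b) Take a family in $\HH(R,\emptyset)$ parametrised by a sphere. By (P2) and isothermal coordinates, we may replace $R$ by a round disc with its standard complex structure. Pulling back by $z\mapsto tz$ deforms the family to operators that are constant in $z$, and these form an affine space. So the family extends over a ball, except that some members may now jump everywhere. Jumping at $N$ given points has real codimension at least $4N$. For large $N$, a small perturbation therefore moves the whole ball into $\HH(R,\emptyset)$, and it moves the sphere within that space. Thus $\HH(R,\emptyset)$ is weakly contractible, as is $\D(R,\emptyset)$. \qed

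The next step is a twofold delooping. Part (a) above supplies the group-like property that such arguments need; compare [Ku].

\stm{Lemma 2.3}{The pair $(R,\partial R)$ is good.}

\pf Let $A$ be either empty or the union of the two horizontal sides, and put $W_t=\{t\}\times I$. We show that if $(R,A)$ is good, then so is $(R,A\cup W_0\cup W_1)$. Starting from Lemma 2.2(b) and applying this twice, with a quarter turn in between, proves the lemma.

Let $R'=[\frac12,1]\times I$, and consider the square
$$\begin{matrix}\HH(R,A\cup W_0\cup R')&\longrightarrow&\HH(R',R')\\
\downarrow&&\downarrow\\
\HH(R,A\cup W_0)&\longrightarrow&\HH(R',A\cap R').\end{matrix}\eqno(4)$$
We claim that it is homotopy cartesian. Resolve the bottom row by the walls $W_t$, $\frac12<t<1$, as in (P4). Let $x$ be a point of the target with walls $t_0<\dots<t_p$. The part of $R'$ to the left of $W_{t_0}$ shrinks onto that wall. So by (P2) and (P3), the homotopy fibre over $x$ is the space $\Phi(t_0,x)$ of structures on $[0,t_0]\times I$ that have no jumps on $A\cup W_0$ and agree with $x$ along $W_{t_0}$.

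Forgetting a wall other than the first does not change this fibre. Forgetting the first induces the map $\Phi(t_0,x)\to\Phi(t_1,x)$ that attaches the strip $x|_{[t_0,t_1]\times I}$. Whether this map is an equivalence depends only on the path component of the strip, among strips with no jumps on $A\cup W_{t_0}\cup W_{t_1}$. By Lemma 2.2(a) we may assume that the strip has no jumps at all. The map is then an equivalence by (P2).

So all face maps induce equivalences of homotopy fibres. By Segal's theorem ([Se1, Prop.\ 1.6]; see [ER] for the semi-simplicial form), the map of realisations has the same homotopy fibres $\Phi$. These are also the homotopy fibres of the top row, which proves the claim.

The corresponding square for $\D$ is homotopy cartesian, because it is cartesian and its rows are fibrations. The upper right corner of (4) is good by (P1). The lower left corner is good because it shrinks onto $W_0$. The lower right corner is good by hypothesis. Hence the upper left corner is good, and by (P2) so is $(R,A\cup W_0\cup W_1)$. \qed

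\noindent{\it Proof of Theorem 2.1.} Apply (P4) to an annulus $R$, with $A=\partial R$ and radial walls. Any non-empty finite set of walls cuts $R$ into squares with no jumps on their boundaries. By (P1), (P3) and Lemma 2.3, the pair $(R,\partial R)$ is good. Now apply (P4) to $B$, with the circles of latitude as walls. The pieces are annuli and two discs, with no jumps on their boundaries. So $(B,\emptyset)$ is good. \qed

\sect{3. Local numerical invariants}

Let $\pi\colon\widetilde X\to X$ be the blow-up of a point $y$, with exceptional divisor $\ell$. After a twist, any determinant on $\widetilde X$ has the form $\widetilde\Lambda=\pi^*\Lambda-a\ell$ with $0\leq a<r$. We then speak of a {\em blow-up of degree $a$}. In this section and the next, bundles on $\widetilde X$ are indexed by $k=c_2+a(a-1)/2$. This constant shift does not affect slopes. Define $q\colon\Z/r\to\Z$ by $q(u)=u(r-u)$ for $0\leq u<r$.

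We reduce bundles along $\ell$ by elementary modifications, as in [FM]. Suppose that $\widetilde E|_\ell=\bigoplus\OO(d_j)$ has positive spread. Let $S=\OO(d_1)^u$ be the sum of the summands of top degree, let $Q$ be the quotient, and let $\widetilde E'$ be the kernel of $\widetilde E\to Q$. There is an exact sequence
$$0\to Q(1)\to\widetilde E'|_\ell\to S\to0 .$$
So the spread decreases, and the degree on $\ell$ drops by $u$ modulo $r$. A Chern class computation gives
$$2r\big(\Delta(\widetilde E)-\Delta(\widetilde E')\big)=2\kappa+q(u),\qquad \kappa=u\sum_{j>u}(d_1-d_j-1).\eqno(5)$$
After finitely many steps the spread is zero. The bundle is then a twist of $\pi^*E$, where $E=(\pi_*\widetilde E)^{\vee\vee}$.

The {\em type} $\tau$ of $\widetilde E$ is the list of the pairs $(u,d_1)$ met on the way. Write $u_i,\kappa_i$ for the numbers at the $i$-th step, and put $\kappa(\tau)=\sum\kappa_i$. Define the {\em local charge} $m(\tau)$ by $c_2(E)=k-m(\tau)$. Then (5) gives
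$$2r\,m(\tau)=2\kappa(\tau)+\sum q(u_i)-q(a),\qquad \sum u_i\equiv a \pmod r.\eqno(6)$$
The bundles that are balanced on $\ell$ make up the {\em generic} type, for which $\kappa=m=0$.

\stm{Lemma 3.1}{Every other type satisfies $1\leq m(\tau)\leq\kappa(\tau)$. If $a\neq0$, then $m(\tau)<\kappa(\tau)$.}

\pf We have $q(-u)=q(u)$. For $0\leq u,v<r$, the number $q(u)+q(v)-q(u+v)$ equals $2uv$ if $u+v\leq r$, and $2(r-u)(r-v)$ otherwise. So $q$ is subadditive, and strictly so on non-zero residues.

A step of spread one has $\kappa_i=0$ and is the last step. Let $u_*$ be its value of $u$, with $u_*=0$ if there is no such step. Let $\sum'$ denote the sum over the other steps, of which there is at least one. For each of them $\kappa_i\geq u_i\geq1$, so $q(u_i)\leq(r-1)\kappa_i$.

Subadditivity and (6) give $2rm\geq2\kappa>0$. Since $u_*\equiv a-\sum'u_i$, we also have $q(u_*)\leq q(a)+\sum'q(u_i)$, with strict inequality if $a\neq0$. Therefore
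$$2rm\leq2\kappa+2{\sum}'q(u_i)\leq2r\kappa,$$
and the first inequality is strict if $a\neq0$. \qed

Let $\Lo$ be the stack of bundles with determinant $\widetilde\Lambda$ on the formal neighborhood of $\ell$, and let $\Lo_\tau$ be the locus of type $\tau$. It can be treated as a smooth stack of finite type with finitely many types. Indeed, bundles of spread greater than $N$ have codimension at least $N$, so for $N\gg k$ they may be discarded in all that follows. The remaining types are determined on the curve $(N+1)\ell$. Passing from one thickening of $\ell$ to the next is a smooth surjection with contractible fibres.

\stm{Lemma 3.2}{The stack $\Lo$ has the homotopy type of the classifying space of the gauge group on $\ell$. Each $\Lo_\tau$ is smooth of codimension $\kappa(\tau)$. The types can be ordered, starting with the generic one, so that every initial union of strata is open.}

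\pf The first claim holds because all $\bar\partial$-operators on $\ell$ are integrable.

The bundles on $\ell$ whose maximal destabilising subbundle is $S=\OO(d_1)^u$ form a smooth locally closed substack. Its codimension is $\dim\Ext^1(S,Q)$, which is the number $\kappa$ in (5). Moreover $\widetilde E(-\ell)$ is the kernel of $\widetilde E'\to S$. So on this locus $\widetilde E\mapsto\widetilde E'$ is the projection from an open subset of a relative Quot scheme. It is smooth because $\Ext^1(Q(1),S)=0$. The second claim follows by induction on the number of steps.

For the third claim, order first by $d_1$, then by $u$, and then by the type of $\widetilde E'$. \qed

\sect{4. Stratifications: blowing up and blowing down}

\stm{Proposition 4.1}{Let $(\widetilde X,\widetilde\Lambda)$ be a blow-up of degree $a$ of $(X,\Lambda)$, and let $s\in\{1,2\}$.

{\rm(i)} If $(X,\Lambda)$ has slope $s$, then so has $(\widetilde X,\widetilde\Lambda)$.

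{\rm(ii)} If $a\neq0$, the converse holds.

{\rm(iii)} If $a=0$ and $(\widetilde X,\widetilde\Lambda)$ has slope $1$, then $H_i(\B_k(X),\M_k(X);\Z)=0$ for $i\leq k-c$.}

\pf Give $X$ an admissible K\"ahler class $\omega$, and give $\widetilde X$ the polarisation $\pi^*\omega$. Then $\widetilde E$ is stable exactly when $E=(\pi_*\widetilde E)^{\vee\vee}$ is. Since $(K_{\widetilde X}+n\ell)\cdot\pi^*\omega<0$, Serre duality gives $H^2(\End\widetilde E(-n\ell))=0$ for all $n$. So the restriction map $\M_k(\widetilde X)\to\Lo$ is smooth.

Let $\T$ be the homotopy fibre product of $\Lo$ and $\B_k(\widetilde X)$ over the classifying space of the gauge group on $\ell$. By Lemma 3.2, $\T\simeq\B_k(\widetilde X)$. We have maps
$$\M_k(\widetilde X)\longrightarrow\T\longrightarrow\Lo ,$$
where the second is a fibration and the composite is smooth. Let $\M_\tau$ and $\T_\tau$ be the preimages of $\Lo_\tau$. Their normal bundles are both pulled back from that of $\Lo_\tau$. By the Thom isomorphism, there is a spectral sequence converging to $H_i(\T,\M_k(\widetilde X))$ whose terms in total degree $i$ are
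$$H_{i-2\kappa(\tau)}(\T_\tau,\M_\tau).\eqno(7)$$
This holds with coefficients in any local system on $\T$.

We now identify these pairs. By section 3, $\Lo_\tau$ is the quotient by $SL_r(\widehat\OO_y)$ of the variety ${\mathcal N}_\tau$ of modifications of type $\tau$ of the trivial bundle. The stratum $\M_\tau$ is the associated ${\mathcal N}_\tau$-bundle over $\M_{k-m}(X)$, where $m=m(\tau)$. So $\M_\tau\to\Lo_\tau$ has homotopy fibre $\M^f_{k-m}(X)$, with frames at $y$. The fibre of $\T_\tau\to\Lo_\tau$ classifies topological bundles on $\widetilde X$ with a prescribed restriction near $\ell$. A point of ${\mathcal N}_\tau$ is trivialised off $\ell$, and gluing along this trivialisation identifies that fibre with $\B^f_{k-m}(X)$. Hence the map $\M_\tau\to\T_\tau$ is given on homotopy fibres over $\Lo_\tau$ by
$$\M^f_{k-m}(X)\longrightarrow\B^f_{k-m}(X).\eqno(8)$$
In particular it has the same connectivity as (8). For the generic type, ${\mathcal N}_\tau$ is a Grassmannian, and it is a point if $a=0$.

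(i) Suppose that (8) is $(s(k-m)-c)$-connected. Since $2\kappa\geq sm$, all the groups (7) vanish for $i\leq sk-c$. The fundamental groups of $\M_k(\widetilde X)$ and $\T$ arise from those of the open strata by killing the meridians of the strata with $\kappa=1$. For large $k$ these strata correspond component by component. So the map is then bijective on $\pi_0$ and $\pi_1$, and the Hurewicz theorem applies.

(ii) We use backward induction over the strata, in the manner of [Se2]. Choose $c$ so that the map for $\widetilde X$ is $(sk-c+2)$-connected for all $k$. We prove by induction on $k$ that the map for $X$ is $(sk-c)$-connected. There is nothing to prove when $sk-c<0$, so assume $sk-c\geq0$.

By Lemma 3.1, every non-generic stratum has $\kappa\geq m+1\geq2$. These strata therefore do not affect $\pi_0$ or $\pi_1$. So the map of open strata is bijective on both, and every local system on the open stratum of $\T$ extends to $\T$. Since $m\geq1$, the inductive hypothesis applies to (8). Since $2\kappa-sm\geq1$, the non-generic terms (7) vanish for $i\leq sk-c+1$. In degrees at most $sk-c$, the generic term therefore injects into $H_*(\T,\M_k(\widetilde X))$, which is zero there. By the Hurewicz theorem the map of open strata is $(sk-c)$-connected. So is the map for $X$.

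(iii) Run the same induction with constant coefficients $\Z$, on the statement that the relative homology vanishes in degrees at most $k-c$. By the Serre spectral sequence, such vanishing passes from the unframed pair to the pair (8), and from there to $(\T_\tau,\M_\tau)$. The inequality needed is $2\kappa-m\geq1$, and it holds by Lemma 3.1. \qed

\sect{5. Surfaces of slope two}

\stm{Proposition 5.1}{If $s(X,\Lambda)=2$ in {\rm(1)}, then $(X,\Lambda)$ has slope $2$.}

\pf Suppose first that $X$ has a morphism to $\PP^1$ whose general fibre $f$ is a rational curve with $r\nmid\Lambda\cdot f$. If $X=\PP^1\times\PP^1$, the claim follows from Theorem 2.1 and Proposition 1.4. If $X$ is the Hirzebruch surface $\Sigma_n$ with $n\geq1$, blow up a point off the negative section, with degree $1$. The result is also a blow-up of $\Sigma_{n-1}$, and the fibre degree is unchanged. So the claim follows by induction from Proposition 4.1(i) and (ii). Any other such $X$ is an iterated blow-up of some $\Sigma_n$ over $\PP^1$, and (i) applies.

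We reduce the general case to this one. By (ii) we may make blow-ups of non-zero degree freely. After blow-ups of degree $1$, we may assume that there is a sequence of point blow-ups $X=X_n\to\dots\to X_0=\PP^2$. Let $h$ be the class of a line.

If $r\geq3$, blow up a general point with degree $a\in\{1,2\}$. The lines through that point give a ruling with fibre degree $\Lambda\cdot h-a$. For at least one choice of $a$ this is not divisible by $r$.

If $r=2$, put $w=\Lambda-K$ modulo $2$. A blow-up of degree $1$ replaces $w$ by its pull-back, so $w$ is still non-zero. Let $i$ be the least index for which the push-forward of $w$ to $X_i$ is non-zero. By (i) we may assume that $X=X_i$.

If $i=0$, then $\Lambda\cdot h$ is even, and one blow-up of degree $1$ gives a ruling of odd fibre degree.

If $i>0$, then $w$ is the class of the exceptional curve $\ell$ over a point $y\in X_{i-1}$. On an iterated blow-up of the plane, every point has a Zariski neighborhood isomorphic to an open subset of the affine plane. Take the pencil of lines through $y$ in such a chart. Its base points on $X_i$ lie off $\ell$, and we resolve them by blow-ups of degree $1$. The resulting ruling has $w\cdot f=\ell\cdot f=1$. As $K\cdot f=-2$, the degree $\Lambda\cdot f$ is odd. \qed

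\sect{6. The spin case}

\stm{Proposition 6.1}{If $r=2$ and $\Lambda\equiv K \pmod 2$, then $(X,\Lambda)$ has slope $1$.}

Blow-ups of degree $1$ preserve the hypothesis, and any two rational surfaces have a common iterated blow-up. By Proposition 4.1(i) and (ii), we may therefore assume in this section that $X=B\times C$ and $\Lambda=\OO$. The blow-up of degree $0$ of this pair has slope $2$ by Proposition 5.1. So Propositions 4.1(iii) and 1.4 give
$$H_i(\B_k,\U_k;\Z)=0\quad\text{for } i\leq k-c.\eqno(9)$$
The top cell of $X$ splits off after suspension, so $\pi_1(\B_k)=[X,S^3]=\pi_4(S^3)=\Z/2$. To deal with this group we use jumping fibres, following [BHMM] and [HM].

A bundle $E\in\U_k$ is trivial on the general fibre. The sheaf $R^1p_*E(-1)$ has length $k$, and its divisor defines a map $\U_k\to\mathrm{Sym}^kB$. Suppose that $E_b=\OO(d)\oplus\OO(-d)$ with $d>0$, and let $E'$ be the kernel of $E\to\OO(-d)$. Then the multiplicity of $b$ drops by $d$. The bundle $E$ is recovered from a quotient $E'_b\to\OO(d)$, and these quotients depend on $2d+1$ parameters. Call a jump {\em simple} if it has multiplicity one. In that case $E'_b$ is trivial, and the quotients $\OO^2\to\OO(1)$ form a copy of $PGL_2$.

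\stm{Lemma 6.2}{For large $k$, the map $\pi_1(\U_k)\to\pi_1(\B_k)$ is an isomorphism. The generator is the essential loop in the $PGL_2$ of any simple jump.}

\pf The bundles with only simple jumps form a dense open substack, by the dimension count in the next proof. Its fundamental group therefore surjects onto $\pi_1(\U_k)$. It fibres over the space of configurations of $k$ points in $B$. The fibre is a $(PGL_2)^k$-bundle over a stack of rank two bundles on $B$ with fixed determinant, and that stack is connected and simply connected. So $\pi_1(\U_k)$ is generated by loops $e_1,\dots,e_k$ with $e_i^2=1$, together with one lift of each standard half twist.

These lifts can be chosen null-homotopic in $\U_k$. Let $D\subset B$ be a disc containing the two points to be exchanged. Over $D\times C$, take the extension $E_t$ of $\OO(1)$ by $\OO(-1)$ whose class is $z^2-t$ times a generator of $H^1(C,\OO(-2))$. For small $t\neq0$ it has two simple jumps, at $\pm\sqrt t$. Near $\partial D\times C$ it can be trivialised holomorphically in $t$. Glue it there to a fixed bundle with $k-2$ simple jumps outside $D$. We obtain a disc in $\U_k$ whose boundary lifts the half twist.

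The half twists permute the $e_i$ transitively by conjugation. So the $e_i$ become equal in $\pi_1(\U_k)$, and this group has order at most two. By (9) it maps onto $\pi_1(\B_k)$. \qed

\stm{Lemma 6.3}{Let ${\mathcal L}$ be the sign local system over a field of characteristic other than $2$. Then $H_*(\B_k;{\mathcal L})=0$, and for large $k$ we have $H_i(\U_k;{\mathcal L})=0$ for $i<k-1$.}

\pf The connected $H$-space $\Omega^4_0BSU(2)$ acts on $\B^f_k$ by gluing near the base point. Its essential loop gives a homotopy from the identity of $\B_k^f$ to itself, with monodromy $-1$ on ${\mathcal L}$. Hence $H_*(\B^f_k;{\mathcal L})=0$. The Serre spectral sequence gives the same for $\B_k$.

Let $\Omega\subset\U_k$ be the open substack of bundles with at least one simple jump. Take a divisor with a simple point, and a small neighborhood of it in $\mathrm{Sym}^kB$. Removing that jump exhibits the preimage of this neighborhood as a bundle with fibre $PGL_2$. By Lemma 6.2, ${\mathcal L}$ is non-trivial on the fibre, so the fibre has no ${\mathcal L}$-cohomology. The Leray spectral sequence now gives $H^*(\Omega;{\mathcal L})=0$.

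Repeated modification reduces any $E\in\U_k$ to a pull-back from $B$. The degrees $d_i$ of the steps add up to $k$. So the bundles with exactly $n$ distinct jumps form a stack of dimension at most
$$-3+n+\sum(2d_i+1)\leq3k+n-3,$$
whereas $\dim\U_k=4k-3$. Outside $\Omega$ we have $n\leq k/2$. So the complement of $\Omega$ has real codimension at least $k$. \qed

\noindent{\it Proof of Proposition 6.1.} By Proposition 1.4, the conclusions of (9) and of the two lemmas also hold for $\M_k$ when $k$ is large. Let $\Z^-$ be the integral sign system. In degrees at most $k-c$, the homology of $(\B_k,\M_k)$ with coefficients in $\Z^-/p$ vanishes for every prime $p$. For $p=2$ this follows from (9), and for odd $p$ from Lemma 6.3. By finite generation it vanishes with coefficients in $\Z^-$. The group ring of $\Z/2$ is an extension of $\Z^-$ by $\Z$. So the relative homology of the universal covers vanishes in the same range, and the Hurewicz theorem applies. \qed

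\sect{7. The optimal range}

\subsect{7.1 Upper bounds}

Let $\omega$ be an admissible K\"ahler class. An $n$-connected map is injective on cohomology in degrees at most $n$. So it is enough to find non-zero classes on ${\mathcal C}_k$ that vanish on ${\mathcal{MI}}_k$.

\stm{Lemma 7.1}{For $k\geq0$, the map $\iota_k$ is not $(2k+c)$-connected.}

\pf After tensoring with a power of $K$, we may assume that $K\cdot\omega\leq\nu(E)\cdot\omega\leq0$. Then $H^0(E)=H^2(E)=0$ for every stable $E$. Let $V$ be minus the index of the Dolbeault operator, a class in the $K$-theory of ${\mathcal C}_k$. On ${\mathcal{MI}}_k$ it is the vector bundle with fibres $H^1(E)$, of rank at most $k+c$. So $c_j(V)$ vanishes there for $j>k+c$.

The space $BSU(r)$ is rationally a product of Eilenberg--MacLane spaces. Hence $H^*({\mathcal C}_k;{\mathbb Q})$ is the polynomial ring on the positive degree K\"unneth components of the classes $c_2,\dots,c_r$ of the universal bundle ${\mathbb E}$, as in [AB]. Because of the framing, every $c_i({\mathbb E})$ lies in the ideal generated by $H^{>0}(X)$. A product of three of them is therefore zero. By the index theorem, $\ch_i(V)=0$ for $i>2r-2$, and $\ch_{2r-2}(V)$ is a non-zero multiple of $\int_Xc_r({\mathbb E})^2$, which is non-zero.

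Thus $\gamma(t)=\sum c_j(V)t^j$ equals $\exp g(t)$ for a polynomial $g$ of degree $2r-2$. Suppose that $2r-2$ consecutive coefficients of $\gamma$ vanish. The equation $\gamma'=g'\gamma$ then makes all later ones vanish, and it has no non-zero polynomial solution over a domain. So $c_j(V)\neq0$ for some $j$ with $k+c<j\leq k+c+2r$. \qed

\stm{Lemma 7.2}{If $r=2$ and $\Lambda\equiv K\pmod2$, then for $k\geq0$ the map $\iota_k$ is not $(k+c)$-connected.}

\pf After a twist, $\Lambda=K$. The Dolbeault operator on $E$ is then a real Dirac operator, so $V$ comes from a class $V_{\mathbb R}$ in $KO({\mathcal C}_k)$. As before, $H^0(E)=H^2(E)=0$ for stable $E$. So on ${\mathcal{MI}}_k$ the class $V_{\mathbb R}$ is a real vector bundle of rank at most $k+c$, and its higher Stiefel--Whitney classes vanish.

For any $j$, glue $j$ standard instantons in disjoint balls onto a connection of charge $k-j$. Let each gluing parameter run through the essential loop in $SO(3)$. This gives a map $(S^1)^j\to{\mathcal C}_k$. The index bundle of one instanton over this loop is the M\"obius bundle [AJ]. By excision, $V_{\mathbb R}$ pulls back to the sum of the $j$ M\"obius bundles and a trivial class. Hence $w_j(V_{\mathbb R})\neq0$ for every $j$. \qed

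\subsect{7.2 The theorem}

\stm{Theorem 7.3}{Let $X$ be a rational surface with a K\"ahler metric satisfying $K\cdot\omega<0$. Fix a rank $r\geq2$ and a determinant $\Lambda$. Put $s=1$ if $r=2$ and $\Lambda\equiv K\pmod 2$, and $s=2$ otherwise. Then there is a constant $c$ such that, for every $k\geq0$, the inclusion ${\mathcal{MI}}_k(X)\to{\mathcal C}_k(X)$ is $(sk-c)$-connected and is not $(sk+c)$-connected.}

\pf The lower bound is Propositions 5.1 and 6.1, together with the Kobayashi--Hitchin correspondence. The upper bound is Lemmas 7.1 and 7.2. \qed

Taubes' patching maps ${\mathcal{MI}}_k\to{\mathcal{MI}}_{k+1}$ commute up to homotopy with equivalences ${\mathcal C}_k\simeq{\mathcal C}_{k+1}$ [Ta]. So they too are $(sk-c)$-connected. The only spin rational surfaces are the even Hirzebruch surfaces, which gives the following special case.

\stm{Corollary 7.4}{For $SU(2)$ and $K\cdot\omega<0$, the connectivity of $\iota_k$ is $k+O(1)$ on the surfaces $\Sigma_{2n}$, and $2k+O(1)$ on every other rational surface.}

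Without the condition on $\omega$ the moduli space may be singular. Call an instanton {\em regular} if $H^2(\End_0E)=0$.

\stm{Corollary 7.5}{For every K\"ahler metric on a rational surface, the inclusion of the regular irreducible instantons in ${\mathcal C}_k(X)$ is $(sk-c)$-connected, and $\iota_k$ is $(k-c)$-connected.}

\pf Join $\omega$ to an admissible K\"ahler class $\omega_1$, and repeat the proof of Proposition 1.2. The groups $\Hom(F_i,F_j\otimes K)$ need not vanish now, but their dimensions are bounded independently of $k$ and $t$. To see this, pass to the double duals of the stable factors of the $F_i$, with their Hermitian--Einstein metrics. The Bochner formula and Moser iteration give $\sup|\phi|^2\leq c\int|\phi|^2$ for every such homomorphism $\phi$, and this bounds the dimension.

The estimate of Lemma 1.1 then changes only by a constant. So the bundles that are stable for just one of $\omega$ and $\omega_1$ have codimension at least $k-c$, measured from the expected dimension. The regular locus is smooth and contains the bundles that are stable for both. This gives the first claim.

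For large $k$ it also follows that $\M_k^f(X,\omega)$ has the expected dimension, so it is a local complete intersection. In such a space, the complement of a closed analytic subset of codimension $\kappa$ has $(\kappa-1)$-connected inclusion [HL]. This gives the second claim. \qed

We have not determined the constant $c$. Nor do we know the exact range for the singular moduli spaces that can occur when $K\cdot\omega\geq0$. The reduction in section 5 changes the ruling, so it does not apply to irrational surfaces.

\vspace{5mm}
\centerline{\large\bf References}
\vspace{3mm}
{\setlength{\parindent}{0pt}\setlength{\parskip}{2mm}

[AB] Atiyah, M. F. -- Bott, R. {\em The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A {\bf 308} (1983) 523--615

[AJ] Atiyah, M. F. -- Jones, J. D. S. {\em Topological aspects of Yang--Mills theory}, Comm. Math. Phys. {\bf 61} (1978) 97--118

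[BHMM] Boyer, C. P. -- Hurtubise, J. C. -- Mann, B. M. -- Milgram, R. J. {\em The topology of instanton moduli spaces. I. The Atiyah--Jones conjecture}, Ann. of Math. {\bf 137} (1993) 561--609

[BS] Bryan, J. -- Sanders, M. {\em Instantons on $S^4$ and $\overline{\mathbb{CP}}{}^2$, rank stabilization, and Bott periodicity}, Topology {\bf 39} (2000) 331--352

[CW] Coskun, I. -- Woolf, M. {\em The stable cohomology of moduli spaces of sheaves on surfaces}, J. Diff. Geom. {\bf 121} (2022) 291--340

[DL] Drezet, J.-M. -- Le Potier, J. {\em Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$}, Ann. Sci. \'Ecole Norm. Sup. {\bf 18} (1985) 193--243

[ER] Ebert, J. -- Randal-Williams, O. {\em Semisimplicial spaces}, Algebr. Geom. Topol. {\bf 19} (2019) 2099--2150

[FM] Friedman, R. -- Morgan, J. {\em On the diffeomorphism types of certain algebraic surfaces. II}, J. Diff. Geom. {\bf 27} (1988) 371--398

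[Ga] Gasparim, E. {\em The Atiyah--Jones conjecture for rational surfaces}, Adv. Math. {\bf 218} (2008) 1027--1050

[Gr] Gravesen, J. {\em On the topology of spaces of holomorphic maps}, Acta Math. {\bf 162} (1989) 247--286

[HL] Hamm, H. -- L\^e, D. T. {\em Rectified homotopical depth and Grothendieck conjectures}, The Grothendieck Festschrift II, Birkh\"auser (1990) 311--351

[HM] Hurtubise, J. -- Milgram, R. J. {\em The Atiyah--Jones conjecture for ruled surfaces}, J. Reine Angew. Math. {\bf 466} (1995) 111--143

[Ki] Kirwan, F. {\em Geometric invariant theory and the Atiyah--Jones conjecture}, The Sophus Lie Memorial Conference (Oslo, 1992), Scand. Univ. Press (1994)

[Ku] Kupers, A. {\em Three applications of delooping to h-principles}, Geom. Dedicata {\bf 202} (2019) 103--151

[LT] L\"ubke, M. -- Teleman, A. {\em The Kobayashi--Hitchin correspondence}, World Scientific (1995)

[Se1] Segal, G. {\em Categories and cohomology theories}, Topology {\bf 13} (1974) 293--312

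[Se2] Segal, G. {\em The topology of spaces of rational functions}, Acta Math. {\bf 143} (1979) 39--72

[Ta] Taubes, C. H. {\em The stable topology of self-dual moduli spaces}, J. Diff. Geom. {\bf 29} (1989) 163--230

[Ti] Tian, Y. {\em The Atiyah--Jones conjecture for classical groups and Bott periodicity}, J. Diff. Geom. {\bf 44} (1996) 178--199
\par}

\end{document}
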